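\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}

\begin{document}
\title{On the critical index in the bilinear Bochner--Riesz problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine the critical index of the bilinear Bochner--Riesz means on
$L^p(\R^2)\times L^q(\R^2)$ for all $2\le p,q\le\infty$. It equals
$\max\{0,\frac14-\frac1p,\frac14-\frac1q,1-\frac2p-\frac2q\}$, and the
maximal operator has the same index. In every dimension we find the
index when the target is $L^r$ with $r\ge2$, and we reduce the other
cases with $p,q\ge2$ to Stein's square function conjecture. We also find
the index in three ranges with an exponent below $2$.
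\end{abstract}
\maketitle

\section{Introduction}
By Fefferman's theorem \cite{F}, a sharp spherical frequency cutoff is
unbounded on $L^p(\R^d)$ when $d\ge2$ and $p\ne2$. The Bochner--Riesz
problem asks how much smoothing repairs this. Put
\[\nu(p)=\frac{d-1}2-\frac dp,\qquad p_d=\frac{2d}{d-1},\]
so that $\nu(p_d)=0$. For $p\ge2$, the symbol $(1-|\xi|^2)_+^\alpha$ is
conjectured to be an $L^p$ multiplier whenever
$\alpha>\max\{0,\nu(p)\}$. In the plane this is the theorem of Carleson
and Sj\"olin \cite{CS}.

The bilinear problem, posed by Bernicot, Grafakos, Song and Yan
\cite{BGSY}, concerns the operators
\[B^\alpha_\rho(f,g)(x)=\frac1{(2\pi)^{2d}}\iint
\Big(1-\frac{|\xi|^2+|\eta|^2}{\rho^2}\Big)_+^\alpha
\hat f(\xi)\hat g(\eta)e^{ix\cdot(\xi+\eta)}\dd\xi\dd\eta .\]
We write $B^\alpha=B^\alpha_1$ and
$B^\alpha_*=\sup_{\rho>0}|B^\alpha_\rho|$. Throughout, $d\ge2$,
$\alpha\ge0$, $1\le p,q\le\infty$ and $\frac1r=\frac1p+\frac1q$. An
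operator $B$ is \emph{of type $(p,q)$} if
$\|B(f,g)\|_r\le C\|f\|_p\|g\|_q$ for all
$f,g\in L^1\cap L^\infty(\R^d)$. The problem is to find the
\emph{critical index} $\alpha(p,q)$, the infimum of those $\alpha$ for
which $B^\alpha$ is of type $(p,q)$. For the sharp cutoff $\alpha=0$,
which is a different question, see \cite{DG,G,X}.

It was shown in \cite{BGSY} that $\alpha(2,2)=0$ and
$\alpha(\infty,2)\le\frac{d-1}2$. For $p,q\ge2$, Jeong, Lee and Vargas
\cite{JLV} dominated $B^\alpha$ by products of square functions and
obtained
\begin{equation}\label{oldupper}
\alpha(p,q)\le\nu(p)_++\nu(q)_+
\end{equation}
in the plane, and for large $p,q$ in higher dimensions. After work of
Jeong and Lee \cite{JL}, Jotsaroop and Shrivastava \cite{JS} reached the
same range for $B_*^\alpha$. In the other direction, \cite{JLV} gives
\begin{equation}\label{oldlower}
\alpha(p,q)\ge\max\Big\{\nu(p)-\frac d{2q},\ \nu(q)-\frac d{2p}\Big\}.
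\end{equation}
These are the best bounds known to us for $p,q\ge2$, and they determine
the index only where it vanishes. In the plane, for example, they leave
$\frac12\le\alpha(\infty,\infty)\le1$ and
$0\le\alpha(\infty,2)\le\frac12$.

To state our result, let $m^\beta(s)=s(1-s)_+^{\beta-1}$ and recall
Stein's square function
\[\mathcal G^\beta f=\Big(\int_0^\infty|m^\beta(\tau|D|^2)f|^2
\frac{\mathrm d\tau}\tau\Big)^{1/2}.\]
Stein's square function conjecture is the assertion
\begin{equation}\tag{S}
\mathcal G^\beta\text{ is bounded on }L^{p_d}(\R^d)\text{ for every }
\beta>\tfrac12 .
\end{equation}
Carbery \cite{C} proved (S) for $d=2$.

\begin{maintheorem}
Let $2\le p,q\le\infty$, and set
\[A=\max\Big\{0,\ \frac{\nu(p)}2,\ \frac{\nu(q)}2,\ \nu(p)+\nu(q)\Big\}.\]
If $\alpha<A$, then $B^\alpha$ is not of type $(p,q)$. If $\alpha>A$,
then $B_*^\alpha$, and hence $B^\alpha$, is of type $(p,q)$ in each of
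the following cases:
\begin{enumerate}
\item[(i)] $d=2$;
\item[(ii)] $d\ge3$ and $r\ge\min\{2,\frac d{d-2}\}$;
\item[(iii)] \textup{(S)} holds in $\R^d$.
\end{enumerate}
\end{maintheorem}

Thus the planar problem is settled for all $p,q\ge2$. The bound
\eqref{oldupper} is sharp there when $p$ and $q$ lie on the same side of
$4$, and is never sharp when $q<4<p$. Conjecture (S) follows from
Sogge's local smoothing conjecture (see \cite{KS,LRS}), and a proof of
the latter in $\R^3$ is given in the preprint \cite{O}. Granting that
preprint, case (iii) covers $d=3$. None of our proofs uses it.

\begin{corollary}
In every dimension $d\ge2$ we have $\alpha(\infty,\infty)=d-1$. Moreover
$\alpha(\infty,2)=\frac14$ for $d=2$, and $\alpha(\infty,2)=\frac d2-1$
for $d\ge3$.
\end{corollary}

When an exponent is below $2$ our results are only partial, and we
postpone them to Section \ref{below}.

The terms $\nu(p)/2$ and $\nu(q)/2$ have no counterpart in the linear
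problem. They come from an idea of Gautam \cite{G}. If Fefferman's
argument is run with boundary points lying in a single coordinate slice
$\{\eta=\eta_0\}$, then the function $g$ can be frozen: it is the same in
every term of the vector-valued inequality, and its norm is paid only
once. In \cite{G} the frozen function fills a cube as large as the whole
Besicovitch configuration. We use the slice $\eta=0$, along which the
normal to the sphere has no $\eta$-component. There $g$ is not
transported, so for tubes of length $R$ it can be shrunk to a ball of
radius about $R^{1/2}$. Aiming all the tubes at this ball produces a
power of $R$, which survives smoothing of the symbol. The term
$\frac d{2q}$ in \eqref{oldlower} already reflects a bump of this width.
Our gain comes from making the output large on the whole bump.

The example also suggests how to prove the upper bound. As in \cite{JLV},
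we dominate $B^\alpha$ by products of two square functions. But we do not
measure these in $L^p$ and $L^q$. The first costs no more in $L^{p_d}$
than in $L^p$, and the integrability saved in this way yields decay for
the second.

\section{Notations and preliminaries}
We write $\hat f(\xi)=\int f(x)e^{-ix\cdot\xi}\dd x$, and $M$ is the
Hardy--Littlewood maximal operator. The letter $R\ge1$ denotes a scale,
which is a power of $2$ in all upper bounds. Constants in $\lesssim$ never
depend on $R$, and $X\lessapprox Y$ means that
$X\lesssim_\varepsilon R^\varepsilon Y$ for every $\varepsilon>0$.

Given a cutoff $\varphi\in C_c^\infty(\{|\xi|<2\})$, let $U(t)$ be the
multiplier operator with symbol $e^{-it|\xi|^2}\varphi(\xi)$. The
dispersive estimate and integration by parts show that its kernel $k_t$
satisfies
\begin{equation}\label{kernel}
|k_t(x)|\lesssim(1+|t|)^{-d/2},\qquad
|k_t(x)|\lesssim_N|x|^{-N}\quad\text{if }|x|\ge10\max\{1,|t|\}.
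\end{equation}
Let $I_1=[-1,1]$, let $I_R=\{R/2<|t|\le R\}$ for $R\ge2$, and define
\[G_Rf(x)=\Big(\frac1R\int_{I_R}|U(t)f(x)|^2\dd t\Big)^{1/2}.\]
Only three cutoffs will occur, and we suppress them, except that we write
$G_R'$ when $\varphi$ vanishes on $\{|\xi|\le\frac18\}$. Fix a cutoff
$\psi$ equal to $1$ on the unit ball.

\begin{lemma}\label{pointwise}
For $\alpha>0$,
\[\sup_{1/2\le\rho\le1}|B^\alpha_\rho(f,g)|\lesssim Mf\,Mg+
\sum_RR^{-\alpha}\big(G_R'f\,G_Rg+G_Rf\,G_R'g\big).\]
\end{lemma}
\begin{proof}
Let $\psi_0=\psi(8\,\cdot)$ and $\psi_1=\psi-\psi_0$. On the support of
the symbol,
\[1=\psi_0(\xi)\psi_0(\eta)+\psi_1(\xi)\psi(\eta)+\psi_0(\xi)\psi_1(\eta).\]
The first term lives where $|\xi|^2+|\eta|^2\le\frac18$. There the symbol
is smooth, uniformly in $\rho$, so this term contributes $O(Mf\,Mg)$.

For the other two, cut off $s\mapsto(1-s/\rho^2)_+^\alpha$ smoothly on
$[-1,0]$ and apply Fourier inversion. For $s\ge0$ this gives
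\[(1-s/\rho^2)_+^\alpha=\int c_\rho(t)e^{-its}\dd t,\qquad
|c_\rho(t)|\lesssim(1+|t|)^{-1-\alpha}.\]
With $s=|\xi|^2+|\eta|^2$, each term takes the form
$\int c_\rho(t)\,U(t)f\,U(t)g\dd t$. Now apply the Cauchy--Schwarz
inequality on each $I_R$.
\end{proof}

\begin{lemma}\label{local}
Let $r\ge1$ and $\gamma\in\R$. Suppose that
\[\|G'_Rf\,G_Rg\|_r\lesssim R^\gamma\|f\|_p\|g\|_q\]
whenever each of $f,g$ is supported in a cube of side $R$. Then the same
estimate holds for all $f,g$.
\end{lemma}
\begin{proof}
Tile $\R^d$ by cubes $Q$ of side $R$, and put $f_Q=f\mathbf 1_Q$. Given
$Q,Q',Q''$, let $L$ be the larger of the distances from $Q$ to $Q'$ and
to $Q''$. Then
\[\|G'_Rf_{Q'}\,G_Rg_{Q''}\|_{L^r(Q)}\lesssim
R^\gamma(1+L/R)^{-2d-2}\|f_{Q'}\|_p\|g_{Q''}\|_q .\]
For $L<10R$ this is the hypothesis. For $L\ge10R$, \eqref{kernel} gives
the better constant $L^{-N}R^{2d}$. Summing in $Q',Q''$ bounds the
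$L^r(Q)$ norm by $R^\gamma a_Qb_Q$, where
$\|a\|_{\ell^p}\lesssim\|f\|_p$ and $\|b\|_{\ell^q}\lesssim\|g\|_q$.
H\"older's inequality in $Q$ finishes the proof.
\end{proof}

\section{Square function estimates}
Our lower bounds use the following version of Gautam's form
\cite[Lemma 3.1(b)]{G} of the lemma of Y.~Meyer in \cite{F}.

\begin{lemma}\label{frozen}
Suppose that $B^\alpha$ is of type $(p,q)$. Let $f_1,\dots,f_N$ and $g$
be given, and assume that the $f_n$ have disjoint supports if $p=\infty$.
Then
\[\Big\|\Big(\sum_n|B^\alpha(f_n,g)|^2\Big)^{1/2}\Big\|_r\lesssim
\|g\|_q\,\Big\|\Big(\sum_n|f_n|^2\Big)^{1/2}\Big\|_p .\]
\end{lemma}
\begin{proof}
Apply the linear operator $B^\alpha(\cdot,g)$ to $\sum\pm f_n$. If
$r<\infty$, average $r$-th powers over the signs and use Khintchine's
inequality, noting that $r\le p$. If $r=\infty$, use
$(\sum|z_n|^2)^{1/2}\le\max_\pm|\sum\pm z_n|$.
\end{proof}

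The upper bounds rest on the next lemma. Part (b) is the usual
consequence of the Stein--Tomas theorem, and part (c) uses the Mellin
transform argument of Kaneko and Sunouchi \cite{KS}.

\begin{lemma}\label{basic}
The following estimates hold.
\begin{enumerate}
\item[(a)] $\|G_Rf\|_2\lesssim\|f\|_2$ and
$\|G_Rf\|_\infty\lesssim R^{-d/2}\|f\|_1$.
\item[(b)] $\|G_Rf\|_s\lesssim R^{-1/2}\|f\|_2$ for
$0\le\frac1s\le\frac12-\frac1d$.
\item[(c)] If \textup{(S)} holds, then
$\|G_Rf\|_{p_d}\lessapprox\|f\|_{p_d}$.
\item[(d)] If $d=3$ and $r\ge2$, then
$\|G_R'f\,G_Rg\|_r\lesssim R^{-1}\|f\|_2\|g\|_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from Plancherel's theorem and \eqref{kernel}.

(b) Let $\sigma_\lambda=\delta(|\xi|^2-\lambda)\dd\xi$ and
\[E_\lambda f(x)=(2\pi)^{-d}\int e^{ix\cdot\xi}\varphi(\xi)\hat f(\xi)
\dd\sigma_\lambda(\xi),\qquad
n_\lambda(f)=\|\varphi\hat f\|_{L^2(\sigma_\lambda)}.\]
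Then $U(t)f=\int_0^4e^{-it\lambda}E_\lambda f\dd\lambda$ and
$\int n_\lambda(f)^2\dd\lambda\lesssim\|f\|_2^2$. By Plancherel's theorem
in $t$,
\begin{equation}\label{planch}
(G_Rf)^2\lesssim R^{-1}\int_0^4|E_\lambda f|^2\dd\lambda .
\end{equation}
The Stein--Tomas theorem \cite[Ch.~IX]{St}, rescaled, states that
\begin{equation}\label{ST}
\|E_\lambda f\|_s\lesssim\lambda^{\frac{d-2}4-\frac d{2s}}n_\lambda(f)
\qquad\text{for }\tfrac{2(d+1)}{d-1}\le s\le\infty .
\end{equation}
The exponents in (b) lie in this range, and for them the power of
$\lambda$ is nonnegative. Minkowski's inequality in \eqref{planch} gives
(b).

(c) For $m\in L^2(\mathrm ds/s)$ let
$\widetilde m(u)=\int_0^\infty m(s)s^{-iu}\,\mathrm ds/s$. If $\hat h$ is
integrable, Plancherel's theorem on the multiplicative group gives
\begin{equation}\label{mellin}
\int_0^\infty|m(\tau|D|^2)h(x)|^2\frac{\mathrm d\tau}\tau
=\frac1{2\pi}\int_\R|\widetilde m(u)|^2\,\big||D|^{2iu}h(x)\big|^2\dd u .
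\end{equation}
Fix $0<\varepsilon<\frac12$, and let $\beta=\frac12+\varepsilon$ and
$m_\pm(s)=s^{-\varepsilon}(e^{\pm is}-1)$. By Stirling's formula,
\begin{align*}
|\widetilde m_\pm(u)|&=|\Gamma(-\varepsilon-iu)|e^{\pm\pi u/2}
\lesssim(1+|u|)^{-\beta},\\
|\widetilde{m^\beta}(u)|&=\Big|\frac{\Gamma(1-iu)\Gamma(\beta)}
{\Gamma(1+\beta-iu)}\Big|\gtrsim(1+|u|)^{-\beta}.
\end{align*}
Take $h=|D|^{2\varepsilon}\varphi(D)f$. For $\tau>0$ we have
$U(\mp\tau)f=\varphi(D)f+\tau^\varepsilon m_\pm(\tau|D|^2)h$. Hence
\eqref{mellin} yields
\[G_Rf\lesssim|\varphi(D)f|+R^\varepsilon\mathcal G^\beta h .\]
Since $|\xi|^{2\varepsilon}\varphi(\xi)$ has an integrable kernel, (S)
implies (c).

(d) The case $r=\infty$ follows from (b), so it suffices to treat $r=2$.
By \eqref{planch} we need only show that
\[\|E_\lambda f\,E_\mu g\|_2\lesssim n_\lambda(f)\,n_\mu(g)
\qquad\text{when }\sqrt\lambda\ge\tfrac18 .\]
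If $\sqrt\mu\ge\frac1{16}$, use \eqref{ST} with $s=4$. Otherwise
$\sigma_\lambda*\sigma_\mu$ is supported in $\{|\zeta|\ge\frac1{16}\}$. In
$\R^3$ its density is at most $\pi/(2|\zeta|)$, and so it is bounded. The
claim then follows from Plancherel's theorem and the Cauchy--Schwarz
inequality.
\end{proof}

\begin{corollary}\label{interp}
Assume \textup{(S)}.
\begin{enumerate}
\item[(a)] If $p,s\ge p_d$ and $f$ is supported in a cube of side $R$,
then $\|G_Rf\|_s\lessapprox R^{\nu(p)}\|f\|_p$.
\item[(b)] Let $1\le q\le p_d$ and $e(q)=-2\nu(q)-(\frac2q-1)_+$. If
\[d\big(\tfrac2q-1\big)_+\le e\le e(q)\qquad\text{and}\qquad
\tfrac1s=\tfrac1q-\tfrac ed,\]
then $\|G_Rg\|_s\lessapprox R^{-e/2}\|g\|_q$.
\end{enumerate}
\end{corollary}
\begin{proof}
Since $G_R$ is the norm of a Hilbert space valued linear operator, the
Riesz--Thorin theorem applies. Interpolate Lemma \ref{basic}(c) with the
$L^2\to L^\infty$ bound in Lemma \ref{basic}(b). As $\nu(p_d)=0$ and
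$\nu(2)=-\frac12$, we get
$\|G_Rf\|_s\lessapprox R^{\nu(p_1)}\|f\|_{p_1}$ for some
$p_1\in[2,p_d]$. On the cube,
$\|f\|_{p_1}\le R^{\nu(p)-\nu(p_1)}\|f\|_p$, and (a) follows.

The admissible pairs $(\frac1q,e)$ in (b) form the convex quadrilateral
with vertices $(\frac1{p_d},0)$, $(\frac12,0)$, $(1,d)$ and
$(\frac12,1)$. At these four points the estimate is contained in Lemma
\ref{basic}(a)--(c).
\end{proof}

\section{Proof of the Main Theorem}\label{proof}
\subsection*{Lower bounds}
Suppose that $B^\alpha$ is of type $(p,q)$, where $r\ge1$. We first show
that
\begin{equation}\label{nec1}
\alpha\ge\nu(p)/2 .
\end{equation}
Fix $\frac12<\kappa<1$ and put $w=R^\kappa$. Choose a nonzero,
nonnegative $a\in C_c^\infty((1,2))$. Let $b$ on $\R^{d-1}$ and $\chi$ on
$\R^d$ be smooth, radial and nonnegative, supported in the unit ball and
equal to $1$ on the ball of radius $\frac12$. For $\theta\in S^{d-1}$,
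write $x^\perp$ for the component of $x$ orthogonal to $\theta$, and set
\[f_\theta(x)=e^{i\theta\cdot x}\,a(\theta\cdot x/R)\,b(x^\perp/w),
\qquad g(x)=\chi(x/w).\]
The pair $(f_\theta,g)$ has its frequencies concentrated near the point
$(\theta,0)$ of the slice $\eta=0$, and $g$ does not depend on $\theta$.
We claim that for large $R$,
\begin{equation}\label{reach}
|B^\alpha(f_\theta,g)(x)|\gtrsim R^{-\alpha}\qquad\text{if }|x|\le w/2 .
\end{equation}

By rotation we may take $\theta=e_1$. Write $x=(x_1,x')$ and substitute
$\xi=(1+\tau/R,\xi'/w)$ and $\eta=\eta'/w$. Then
$R^\alpha e^{-ix_1}B^\alpha(f_\theta,g)(x)$ equals
\begin{multline*}
\frac1{(2\pi)^{2d}}\iiint\Big(-2\tau-\frac{\tau^2}R-\frac R{w^2}
\big(|\xi'|^2+|\eta'|^2\big)\Big)_+^\alpha
\hat a(\tau)\hat b(\xi')\hat\chi(\eta')\\
\times e^{i(x_1\tau/R+x'\cdot\xi'/w+x\cdot\eta'/w)}
\dd\tau\dd\xi'\dd\eta' .
\end{multline*}
The first factor is at most $|2\tau|^\alpha$, and it tends to
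$(-2\tau)_+^\alpha$ almost everywhere because $R/w^2\to0$. Also
$w/R\to0$. By dominated convergence, the expression equals
$c_0\,b(x'/w)\chi(x/w)+o(1)$ uniformly on $|x|\le w$, where
\[|c_0|=\frac1{2\pi}\Big|\int(-2\tau)_+^\alpha\hat a(\tau)\dd\tau\Big|
=\frac{2^\alpha\Gamma(\alpha+1)}{2\pi}\int a(s)s^{-1-\alpha}\dd s>0 .\]
This proves \eqref{reach}.

Now choose $N\approx(R/w)^{d-1}$ directions $\theta_n$ that are
$10w/R$-separated. The functions $f_{\theta_n}$ are uniformly bounded and
have disjoint supports in a ball of radius $3R$. Lemma \ref{frozen} and
\eqref{reach} give
\[N^{1/2}R^{-\alpha}w^{d/r}\lesssim w^{d/q}R^{d/p},
\qquad\text{that is,}\qquad (R/w)^{\nu(p)}\lesssim R^\alpha .\]
Hence $\alpha\ge(1-\kappa)\nu(p)$, and \eqref{nec1} follows as
$\kappa\downarrow\frac12$. By symmetry, $\alpha\ge\nu(q)/2$.

It remains to show that $\alpha\ge\nu(p)+\nu(q)=d-1-\frac dr$, and we may
assume $\alpha<d-1$. The function $B^\alpha(f,g)$ has spectrum in a fixed
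ball, so Bernstein's inequality gives
\begin{equation}\label{origin}
|B^\alpha(f,g)(0)|\lesssim\|f\|_p\|g\|_q .
\end{equation}
Take the focusing Gaussians $\hat f(\xi)=\hat g(\xi)=e^{-z|\xi|^2}$ with
$z=1+iR$. Then $|f(x)|=(4\pi|z|)^{-d/2}e^{-|x|^2/4|z|^2}$, and the right
side of \eqref{origin} is comparable to $R^{d/r-d}$. In polar coordinates
on $\R^{2d}$, the left side is a positive multiple of
\[\Big|\int_0^1(1-s)^\alpha s^{d-1}e^{-s}e^{-iRs}\dd s\Big|
=\big(e^{-1}\Gamma(\alpha+1)+o(1)\big)R^{-1-\alpha}.\]
Here the main term comes from the endpoint $s=1$, while $s=0$ contributes
$O(R^{-d})$. Thus $-1-\alpha\le\frac dr-d$, as required.

\subsection*{Upper bounds at one scale}
We show that in cases (i)--(iii),
\begin{equation}\label{single}
\|G_R'f\,G_Rg\|_r\lessapprox R^A\|f\|_p\|g\|_q .
\end{equation}
By Lemma \ref{local}, we may assume that $f$ and $g$ are supported in
cubes of side $R$.

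In case (ii), use Lemma \ref{basic}(b) twice with $s=2r$ if
$r\ge\frac d{d-2}$. Otherwise $d=3$ and $r\ge2$, and we use Lemma
\ref{basic}(d). Either way the left side of \eqref{single} is
\[\lesssim R^{-1}\|f\|_2\|g\|_2\le R^{d-1-d/r}\|f\|_p\|g\|_q ,\]
and $d-1-\frac dr\le A$.

By Carbery's theorem, case (i) is contained in case (iii). So assume (S).
The cutoffs now play no role, and we may suppose that $p\ge q$. If
$p\le p_d$, apply Corollary \ref{interp}(b) with $e=0$ to both factors.
If $q\ge p_d$, apply Corollary \ref{interp}(a) with $s=p$ to $f$ and with
$s=q$ to $g$. In the remaining case $q<p_d<p$, put
\[e=\min\{\nu(p),e(q)\},\qquad \frac1{s_1}=\frac1p+\frac ed,\qquad
\frac1{s_2}=\frac1q-\frac ed .\]
Since $e\le\nu(p)$, we have $s_1\ge p_d$. Therefore
\begin{equation}\label{mixed}
\|G'_Rf\,G_Rg\|_r\le\|G'_Rf\|_{s_1}\|G_Rg\|_{s_2}
\lessapprox R^{\nu(p)-e/2}\|f\|_p\|g\|_q .
\end{equation}
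As $e(q)=-2\nu(q)$ for $q\ge2$, the exponent equals
$\max\{\nu(p)/2,\nu(p)+\nu(q)\}$. This proves \eqref{single}. Together
with Lemma \ref{pointwise}, it shows that $B^\alpha$ is of type $(p,q)$
for $\alpha>A$.

\subsection*{The maximal operator}
For $k\in\mathbb Z$ put $G_{R,k}f(x)=G_R(f(2^{-k}\cdot))(2^kx)$, and
define $G'_{R,k}$ likewise. Both Lemma \ref{pointwise} and \eqref{single}
can be rescaled. By symmetry, it is thus enough to prove that
\begin{equation}\label{allscales}
\Big\|\sup_kG'_{R,k}f\,G_{R,k}g\Big\|_r\lessapprox R^A\|f\|_p\|g\|_q .
\end{equation}
For $r=\infty$ this is \eqref{single}, so let $r<\infty$. Set
\begin{gather*}
f_k=\big(\psi(2^{-k-1}D)-\psi(2^{4-k}D)\big)f,\\
g_k^\flat=\psi(2^{-k}RD)g,\qquad
g_k^\sharp=\psi(2^{-k-1}D)g-g_k^\flat .
\end{gather*}
Then $G'_{R,k}f=G'_{R,k}f_k$ and
$G_{R,k}g\le G_{R,k}g_k^\sharp+G_{R,k}g_k^\flat$.

Each $g_k^\sharp$ is a sum of $1+\log_2R$ consecutive Littlewood--Paley
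pieces of $g$. Since $p,q\ge2$, we have
$\|(f_k)\|_{\ell^p(L^p)}\lesssim\|f\|_p$ and
$\|(g_k^\sharp)\|_{\ell^q(L^q)}\lessapprox\|g\|_q$. The contribution of
$g_k^\sharp$ to \eqref{allscales} is therefore controlled by replacing the
supremum with an $\ell^r$ norm and applying \eqref{single} and H\"older's
inequality.

For the low frequencies, let $\ell_k=2^{-k}R$ and
\[W_k(x)=\int\ell_k^{-d}(1+|x-y|/\ell_k)^{-d-1}|g(y)|\dd y .\]
When $|t|\le R$, the function $e^{-it|\xi|^2}\varphi(\xi)\psi(R\xi)$ is a
bump adapted to the ball of radius $2/R$. Hence
\begin{equation}\label{weight}
G_{R,k}g_k^\flat\lesssim W_k\lesssim Mg,\qquad
W_k(x)\le(1+|x-x'|/\ell_k)^{d+1}W_k(x').
\end{equation}
Let $s=\max\{r,2\}$, and choose $\vartheta\in[0,1]$ with
$\frac1s=\frac1p+\frac\vartheta q$. If $h$ is supported in a cube of side
$R$, then Lemma \ref{basic}(a) and (b) give
\[\|G'_Rh\|_s\lesssim R^{\frac1s-\frac12}\|h\|_2
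\le R^{(d-1)(\frac12-\frac1s)}\|h\|_s\le R^A\|h\|_s .\]
The last step is trivial for $s=2$, and for $s=r$ it follows from
$A\ge d-1-\frac dr$. For general $h$ and cubes $Q,Q'$ of a tiling of side
$R$, \eqref{kernel} now yields
\[\|G'_Rh\|_{L^s(Q)}\lesssim_NR^A\sum_{Q'}
\big(1+\operatorname{dist}(Q,Q')/R\big)^{-N}\|h\|_{L^s(Q')} .\]
Rescaling and using the slow variation in \eqref{weight}, we obtain
$\|W_k^\vartheta G'_{R,k}f_k\|_s\lesssim R^A\|W_k^\vartheta f_k\|_s$.
Consequently
\[\Big\|\sup_kW_k\,G'_{R,k}f_k\Big\|_r\lesssim R^A\|Mg\|_q^{1-\vartheta}
\Big(\sum_k\int|f_k|^sW_k^{\vartheta s}\Big)^{1/s}.\]

It remains to bound the last factor by $\|f\|_p\|g\|_q^\vartheta$. If
$p<\infty$, it is at most
$\|(\sum|f_k|^2)^{1/2}(Mg)^\vartheta\|_s$ up to a constant, and the
Littlewood--Paley inequality applies. If $p=\infty$, then $s=q$ and
$\vartheta=1$. In this case
$|f_k|^q\lesssim\|f\|_\infty^{q-2}|f_k|^2$, and
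$\sum_k|f_k(x)|^2\dd x\otimes\delta_{2^{-k}}$ is a Carleson measure of
norm $O(\|f\|_\infty^2)$. By \eqref{weight}, $W_k(x')\lesssim Mg(x)$
whenever $|x-x'|\le2^{-k}$. Carleson's inequality \cite[Ch.~II]{St} then
gives the bound. This proves \eqref{allscales} and the Main Theorem.
\qed

\section{Exponents below $2$}\label{below}
The method reaches part of the range $q<2$. Freezing $g$ to a point mass
also gives sharp results with $r<1$.

\begin{theorem}\label{general}
\begin{enumerate}
\item[(a)] Suppose that $d=2$, or that \textup{(S)} holds. If $q<2$ and
$\frac1p+\frac2q\le\frac{3d-1}{2d}$, then
\[\alpha(p,q)=\max\Big\{\frac{\nu(p)}2,\
d-\frac32-\frac dp-\frac{d-1}q\Big\}.\]
\item[(b)] In every dimension, $\alpha(2,1)=\frac d2-\frac14$.
\item[(c)] In every dimension, $\alpha(p,q)=\frac dr-d-\frac12$ whenever
$\frac1r\ge\frac{3d+5}{2d+2}$.
\end{enumerate}
\end{theorem}

The best earlier bound known to us in (b) is $\alpha(2,1)\le\frac d2$; see
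\cite{LW}. The lower bound in (c) is due to \cite{BGSY}.

\begin{proof}
We have $B^\alpha(f,g)(x)=\iint K(x-y,x-z)f(y)g(z)\dd y\dd z$, where $K$
is a multiple of $|v|^{-d-\alpha}J_{d+\alpha}(|v|)$ on $\R^{2d}$. Thus,
with constants $c\ne0$ and $\omega\in\R$,
\begin{equation}\label{bessel}
K(v)=c\,|v|^{-d-\alpha-1/2}\big(\cos(|v|-\omega)+O(|v|^{-1})\big).
\end{equation}

(a) The hypothesis says that $\nu(p)\ge d(\frac2q-1)>0$, and it implies
$q>1$ and $r>1$. So $e=\min\{\nu(p),e(q)\}$ is admissible in Corollary
\ref{interp}(b), and \eqref{mixed} remains valid. With Lemmas
\ref{pointwise} and \ref{local}, this gives the upper bound. The first
lower bound is \eqref{nec1}. For the second, let $f$ and $g$ be the
indicator functions of
\[\big\{R\le|y|\le2R:\ \cos\big(\sqrt{|y|^2+R^2}-\omega\big)\ge\tfrac12
\big\}\quad\text{and}\quad\{R\le|z|\le R+\tfrac1{10}\}.\]
These sets have measures comparable to $R^d$ and $R^{d-1}$, and the cosine
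in \eqref{bessel} is at least $\frac25$ on their product. Hence
\eqref{origin} gives $R^{d-3/2-\alpha}\lesssim R^{d/p+(d-1)/q}$.

\emph{Lower bounds in \textup{(b)} and \textup{(c)}.} If $\hat f$ and
$\hat g$ equal $1$ on the unit ball, then $B^\alpha(f,g)(x)=K(x,x)$. This
lies in $L^r$ only if $\alpha>\frac dr-d-\frac12$, which gives the lower
bound in (c).

For (b), let $g$ tend to the point mass at the origin in Lemma
\ref{frozen}. By Fatou's lemma, the operator
$Tf(x)=\int K(x-y,x)f(y)\dd y$ satisfies the same vector-valued
inequality. Let $w=R^\kappa$, now with $0<\kappa<\frac12$. Put
$f_\theta(y)=e^{i\theta\cdot y/\sqrt2}\chi(y/w)$, where $\theta$ runs over
a maximal $1/w$-separated subset of the sphere. For $R\le|x|\le2R$ and
$|y|\le w$, and with $x^0=x/|x|$,
\[\Phi(x,y):=\sqrt{|x|^2+|x-y|^2}=\sqrt2\,|x|-x^0\cdot y/\sqrt2+o(1).\]
Choose $\theta$ with $|x^0-\theta|\le1/w$. By \eqref{bessel},
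\[|Tf_\theta(x)|\gtrsim R^{-d-\alpha-\frac12}w^d
\Big(\Big|\hat\chi\Big(\frac{w(x^0-\theta)}{\sqrt2}\Big)\Big|
-\Big|\hat\chi\Big(\frac{w(x^0+\theta)}{\sqrt2}\Big)\Big|-o(1)\Big).\]
The first term in the bracket is bounded below, and the second tends to
$0$. There are $O(w^{d-1})$ directions and $r=\frac23$, so
\[R^{-d-\alpha-1/2}\,w^d\,R^{3d/2}\lesssim w^{(d-1)/2}\,w^{d/2}.\]
Letting $\kappa\uparrow\frac12$ gives $\alpha\ge\frac d2-\frac14$.

\emph{Upper bounds in \textup{(b)} and \textup{(c)}.} Decompose $K$
smoothly and dyadically. The piece near the origin is bounded and
compactly supported, and so is of type $(p,q)$. Each remaining piece is a
sum of two kernels
\[R^{-d-\alpha-1/2}e^{\pm i|v|}a_R(v/R),\]
where the $a_R$ are bounded in $C^\infty$ and supported in
$\frac12\le|v|\le2$. Let $B_R$ be the bilinear operator with such a
kernel. We claim that
\begin{equation}\label{L2}
\|B_R(f,g)\|_2\lesssim R^{\gamma-\alpha-(d+1)/2}\|f\|_p\|g\|_q ,
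\end{equation}
with $\gamma=\frac14$ in case (b) and $\gamma=0$ in case (c). On a cube of
side $R$, $B_R(f,g)$ depends only on the values of $f$ and $g$ in the
fivefold enlarged cube. Applying H\"older's inequality on each cube and
then summing, we see from \eqref{L2} that $B_R$ is of type $(p,q)$ with
norm $O(R^{\gamma-\alpha+d/r-d-1/2})$. Summation in $R$ then proves (b)
and (c).

Let $p_0=\frac{2(d+1)}{d+3}$. In the coordinates $(\frac1p,\frac1q)$, the
region in (c) is the triangle with vertices $(1,1)$, $(\frac1{p_0},1)$ and
$(1,\frac1{p_0})$. By symmetry and bilinear interpolation, we need
\eqref{L2} only for $q=1$ and $p\in\{1,p_0,2\}$. By Minkowski's inequality
we may take $g$ to be the point mass at the origin. After rescaling, we
must show that
\[T_Rf(x)=\int e^{\pm iR\Phi(x,y)}a_R(x-y,x)f(y)\dd y\]
maps $L^p$ to $L^2$ with norm $O(R^{\gamma-d/p'})$. This is trivial for
$p=1$. For the other two exponents we may use a partition of unity and
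work near one point $(x,y)\ne(0,0)$.

For fixed $y$, the map $x\mapsto(\tau,\eta)=(1/\Phi,\nabla_y\Phi)$ is a
diffeomorphism onto the part $\tau>0$ of the quadric
\[|\tau y-\eta|^2+|\eta|^2=1 ;\]
its inverse is $x=y-\eta/\tau$. If $y\ne0$, the quadric is an ellipsoid.
Then $x\mapsto\nabla_y\Phi$ has only fold singularities, and its critical
set is immersed into an ellipsoid in $\R^d$. If $y=0$, the quadric is a
cylinder over a sphere. In the same way, if $x\ne0$, then
$y\mapsto(1/\Phi,\nabla_x\Phi)$ parametrizes part of the ellipsoid
$|\tau x|^2+|\zeta-\tau x|^2=1$, so $y\mapsto\nabla_x\Phi$ has only folds.

Thus near each point one of the two maps
$(x,y)\mapsto(x,\nabla_x\Phi)$ and $(x,y)\mapsto(y,\nabla_y\Phi)$ has at
most fold singularities. Under this hypothesis, the theorem of Greenleaf
and Seeger \cite{GS} states that $\|T_R\|_{2\to2}\lesssim R^{-d/2+1/4}$.
This is the case $p=2$.

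For $p=p_0$, choose local coordinates $x=(u,u_d)\in\R^{d-1}\times\R$ in
which $u\mapsto\nabla_y\Phi$ parametrizes a hypersurface of nonzero
Gaussian curvature. To arrange this at the base point, take for the level
set of $u_d$ the preimage of a small sphere if the point is regular, the
critical set if it is a fold, and a section $\tau=\mathrm{const}$ if
$y=0$. The condition then persists nearby. Under this condition, Stein's
oscillatory integral theorem \cite[Ch.~IX, Theorem 1]{St}, in adjoint
form, states that $T_R$ maps $L^{p_0}(\R^d)$ to $L^2(\mathrm du)$ with
norm $O(R^{-d/p_0'})$, uniformly in $u_d$. Integration in $u_d$ completes
the proof.
\end{proof}

\section{Open directions and remarks}
\subsection{Open directions}
\subsubsection*{The remaining exponents}
Theorem \ref{general} leaves much of the range $\min\{p,q\}<2$ open, even
in the plane. We do not know the value of $\alpha(\infty,1)$. Nor do we
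know whether $\alpha(p,q)$ can vanish with $q<2$.

\subsubsection*{The critical order}
We have not decided what happens at $\alpha=A$. The losses
$R^\varepsilon$ in \eqref{single} would first have to be removed.

\subsection{Remarks}
\begin{enumerate}
\item Conjecture (S) enters only through Lemma \ref{basic}(c). That
estimate, for a single scale, could replace (S) in all of our statements.
\item The lower bounds of Section \ref{proof} are unconditional in every
dimension. In particular, $\alpha(p,q)>0$ whenever $r\ge1$ and
$\max\{p,q\}>p_d$, however the other exponent is chosen. A second function
with a small exponent can halve the linear index $\nu(p)$, but it cannot
remove it.
\end{enumerate}

\end{document}
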